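# Polynomial systems over finite abelian groups: sparsification, decision trees and circuit lower bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study sets defined by arbitrarily many conditions $P_i(x)\in E_i$, where the $P_i$ have bounded degree and take values in a fixed finite abelian group. We show that membership can be decided, with one-sided error $\varepsilon$, by a decision tree of depth $\operatorname{polylog}(n/\varepsilon)$ that queries coordinates and the $P_i$. Consequently $\mathrm{MAJ}\circ\mathrm{AND}\circ\mathrm{MOD}_m\circ\mathrm{AND}_{O(1)}$ circuits with arbitrary accepting sets need size $2^{n^{\Omega(1)}}$ to compute $\mathrm{MOD}_q$, for all coprime $m$ and $q$. We also prove the subsystem conjecture of Gowers and Karam with the optimal bound, and extend it to all degrees and all finite abelian groups. The main tool is a Kraft-type inequality for Hilbert functions.

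## 1. Introduction

Let $\Omega$ be an alphabet of size $\kappa\ge2$, and let $\mu$ be the uniform measure on $\Omega^n$, where $n\ge2$. A map from $\Omega^n$ to an abelian group has *degree at most $d$* if it is a sum of functions of at most $d$ coordinates each. This includes polynomials of degree $d$ restricted to $S^n\subseteq\mathbb F_p^n$.

Let $H$ be a nontrivial finite abelian group and $d\ge1$. A *degree-$d$ system over $H$* is a family of conditions $P_i(x)\in E_i$, where $P_i:\Omega^n\to H$ has degree at most $d$ and $E_i\subseteq H$. The number of conditions is unrestricted. Throughout, $0<\varepsilon\le1/4$ and $L=\log(1/\varepsilon)$, with $\log$ to base 2.

### Previous results

Gowers and Karam [GK] showed that solution sets can be approximated from inside by sets of bounded complexity in two cases: linear systems over any $H$, and polynomial systems over $\mathbb F_p^k$ of degree less than $p$. For linear conditions modulo $p$ their bound is $2^{O(L^2)}$. They asked whether $O(L)$ is possible. They also conjectured that a bounded *subsystem* of any linear system modulo $p$ has almost the same solution set.

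For systems of clauses of width $w$, Lovett, Wu and Zhang [LWZ] proved such a statement with $(2+L/w)^{O(w)}$ clauses, improving on Gopalan, Meka and Reingold [GMR].

The same sets arise in circuit complexity. Chattopadhyay and Wigderson [CW] proved that *linear* systems modulo a product of two primes have exponentially small correlation with $\mathrm{MOD}_q$, for $q$ coprime to the modulus. Chattopadhyay and Lovett [CL] extended this to linear systems over any $H$, settling a problem of Beigel and Maciel.

In higher degree, Bourgain's estimate [B, GRS] handles systems in which every $E_i$ is a singleton. For prime-power moduli, lower bounds are now known against majorities of circuits of any constant depth [CHLLTV]. To my knowledge, the case of arbitrary $E_i$ was open already for quadratic systems modulo 6.

### New results

**Theorem 1.** Fix $\Omega,H,d$. For every degree-$d$ system over $H$, with solution set $V$, there is a decision tree of depth $(\log(n/\varepsilon))^{O(1)}$ with the following properties. Each query is a coordinate $x_j$ or a value $P_i(x)$. The tree accepts every point of $V$, and the other points it accepts have measure at most $\varepsilon$.

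A *generalized $\mathrm{MOD}_m$ gate* tests whether the sum of its inputs lies in a given subset of $\mathbb Z_m$. An $\mathrm{ANY}_t$ gate computes any function of $t$ inputs.

**Corollary 2.** Fix $H,d$ and an integer $q\ge2$ coprime to $|H|$. There is $c>0$ such that, for large $n$, the solution set $V\subseteq\{0,1\}^n$ of every degree-$d$ system over $H$ satisfies
$$\Big|\mathbb E_x\,1_V(x)\exp\big(2\pi i a(x_1+\dots+x_n)/q\big)\Big|\le2^{-n^c}\qquad(0<a<q).$$
Hence, for fixed $t,d$ and coprime $m,q\ge2$, every $\mathrm{MAJ}\circ\mathrm{AND}\circ\mathrm{ANY}_t\circ\mathrm{MOD}_m\circ\mathrm{AND}_d$ circuit with generalized gates that computes $\mathrm{MOD}_q$ has top fan-in $2^{n^{\Omega(1)}}$.

An *$\varepsilon$-sparsifier* is a subsystem whose solution set exceeds $V$ by measure at most $\varepsilon$.

**Theorem 3.**

(a) Over any field, every system of equations of degree at most $D$ on $\Omega^n$ has an $\varepsilon$-sparsifier of size at most $\big(6\kappa^2(2+L/D)\big)^D$.

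(b) Every system of linear conditions modulo $p$ on $S^n$, where $S\subseteq\mathbb F_p$, has an $\varepsilon$-sparsifier of size $O_p(L^{p-1})$. This is optimal, even if one may use linear conditions from outside the system.

(c) For fixed $\Omega,H,d$, every degree-$d$ system over $H$ has an $\varepsilon$-sparsifier of size $\varepsilon^{-O(1)}$.

(d) No bound $L^{O(1)}$ holds in (c), even for linear systems over $\mathbb Z_6$ on $\{0,1\}^n$.

Part (b) proves the conjecture of Gowers and Karam, and answers their question negatively for every odd $p$. Part (a) extends the sparsification theorem of [LWZ] from clauses to polynomials. Part (d) shows that Theorem 1 cannot be obtained by passing to a subsystem.

All our approximations are from outside, so they do not replace the internal approximations of [GK]. I do not obtain the bound $2^{-\Omega(n)}$ in Corollary 2, which is known for $d=1$.

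### Method

The tree repeatedly tests a condition that fails with constant conditional probability. The difficulty is that every condition may fail rarely while their failures together have large measure.

We show that, after some coordinates are queried, a rare failure comes from a rare event modulo a single prime (Sections 4 and 5). The tree then queries that event. A supermartingale built from Hilbert functions shows that there are few such queries (Sections 3 and 6).

## 2. Preliminaries

Let $\Pi$ be the set of primes dividing $|H|$, and put $k=|\Pi|$. Except in Theorem 3(a) and Lemma 6, put $D=d|H|$. Implied constants may depend on $\Omega,H,d$, and $\operatorname{poly}(K)$ means $K^{O(1)}$.

A *subcube* $C$ is obtained by fixing some coordinates, and $\mu_C$ is its uniform measure. A *coordinate tree* is a decision tree that queries only coordinates.

Each condition is a conjunction of *inequations* $P(x)\ne c$. The next two lemmas are standard; compare [BBR].

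**Lemma 4.** For each inequation there are functions $f_p:\Omega^n\to\{0,1\}\subseteq\mathbb F_p$, for $p\in\Pi$, of degree at most $D$ and determined by $P(x)$, such that $P(x)=c$ exactly when all $f_p(x)=1$.

*Proof.* Consider a cyclic factor $\mathbb Z_{p^e}$ of $H$. Lift the corresponding component of $P-c$ to an integer sum $X$ of $\{0,1\}$-valued functions of at most $d$ coordinates each. Then $\binom Xj$ has degree at most $dj$. By Lucas's theorem, $\sum_{j<p^e}(-1)^j\binom Xj$ is, modulo $p$, the indicator of $p^e\mid X$. Multiply these indicators over the cyclic factors belonging to $p$. ∎

**Lemma 5.** There is a constant $r\ge2$ such that, for any functions $g_p:\{0,1\}^r\to\mathbb F_p$ $(p\in\Pi)$ of degree at most $D$, some $\omega\ne0$ has $g_p(\omega)=g_p(0)$ for all $p$.

*Proof.* Let $M=D!\prod_{p\in\Pi}p$. By Ramsey's theorem, for large $r$ there are $M$ variables on which the coefficient of a multilinear monomial in each $g_p$ depends only on its degree. Let $\omega$ be their indicator vector. Each $\binom Mj=\frac Mj\binom{M-1}{j-1}$ with $1\le j\le D$ is divisible by every $p\in\Pi$, so $\omega$ works. ∎

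Fix this $r$. A *direction* is a pair $u=(x',\ell)\in\Omega^n\times[r]^n$. The *box* $(x,u)$ has vertices $x^\omega$ for $\omega\in\{0,1\}^r$, where $x^\omega_j=x'_j$ if $\omega_{\ell_j}=1$, and $x^\omega_j=x_j$ otherwise. If $f$ has degree at most $D$, then so does $\omega\mapsto f(x^\omega)$.

For a uniformly random box, conditioning on $\ell$ and applying Cauchy–Schwarz $r$ times gives
$$\Pr[\text{all vertices lie in }X]\ge\mu(X)^{2^r}.\tag{1}$$
Any two distinct vertices are $\rho$-correlated for some $\rho\le1-1/r$. That is, independently for each coordinate, the value is kept with probability $\rho$ and resampled otherwise. Let $T_\rho$ be the associated noise operator.

We use three published results.

**(HC) Hypercontractivity** [O, Chapter 10]. If $t>2$ and $0\le\rho\le(t-1)^{-1/2}\kappa^{1/t-1/2}$, then $\|T_\rho1_X\|_2\le\mu(X)^{1-1/t}$.

**(ES) Exponential sums** [B, GRS]. Fix coprime $m,q$ and $0<a<q$. If $Q$ is a polynomial of bounded degree over $\mathbb Z_m$, then
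$$\Big|\mathbb E_{x\in\{0,1\}^n}\exp\Big(2\pi i\Big(\frac{Q(x)}m+\frac{a\sum_jx_j}q\Big)\Big)\Big|\le2^{-\Omega(n)}.$$

**(PP) The Kahn–Kalai conjecture** [PP]. There is an absolute $c>0$ with the following property. Suppose a random subset of $[n]$ of density $\alpha$ lies in an increasing family $\mathcal B$ with probability at most $1/2$. Then there is a family $\mathcal U$ such that every member of $\mathcal B$ contains a member of $\mathcal U$, and $\sum_{U\in\mathcal U}(c\alpha/\log n)^{|U|}\le1/2$.

## 3. A Kraft inequality and sparsification

Fix a field and $0<\gamma\le1$, and put $z=\gamma/\kappa$. For $A\subseteq\Omega^n$, let $h_j(A)$ be the dimension of the space of restrictions to $A$ of functions of degree at most $j$, with $h_j=0$ for $j<0$. Hilbert functions of this kind were introduced into circuit complexity by Smolensky [S]. Define
$$\operatorname{cap}(A)=\frac{(1-z)\sum_{j\ge0}h_j(A)z^j}{(1+(\kappa-1)z)^n}.$$
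This is monotone in $A$. Also $\operatorname{cap}(\Omega^n)=1$, because $h_j(\Omega^n)-h_{j-1}(\Omega^n)=\binom nj(\kappa-1)^j$.

**Lemma 6.**

(i) If $f$ has degree at most $D$, then
$$\operatorname{cap}(A)\ge\operatorname{cap}(A\cap\{f=0\})+z^D\operatorname{cap}(A\cap\{f\ne0\}).$$

(ii) If $A_b\subseteq\Omega^{n-1}$, for $b\in\Omega$, are the slices of $A$ along one coordinate, then
$$\operatorname{cap}(A)\ge\big(\mathbb E_b\operatorname{cap}(A_b)^{1/\gamma}\big)^\gamma.$$

(iii) $\operatorname{cap}(A)\ge\mu(A)^\gamma$.

*Proof.* (i) Restrict functions of degree at most $j$ from $A$ to $A\cap\{f=0\}$. The kernel contains all products $fg$ with $\deg g\le j-D$. These span a space of dimension $h_{j-D}(A\cap\{f\ne0\})$. Multiply the resulting inequality by $z^j$ and sum.

(ii) Assume $A\neq\emptyset$ and slice along $x_1$. Put $c_b=\operatorname{cap}(A_b)$, and let $b_0$ maximize $c_b$. The kernel of restriction to the slice $b_0$ contains $1[x_1=b]\,g$ for every $b\ne b_0$ and every $g$ of degree at most $j-1$. Hence
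$$h_j(A)\ge h_j(A_{b_0})+\sum_{b\ne b_0}h_{j-1}(A_b).$$
With $\Delta=\sum_b(1-c_b/c_{b_0})$, this gives
$$\frac{\operatorname{cap}(A)}{c_{b_0}}\ge1-\frac{z\Delta}{1+(\kappa-1)z}\ge1-\frac{\gamma\Delta}\kappa\ge\Big(1-\frac\Delta\kappa\Big)^\gamma\ge\big(\mathbb E_b(c_b/c_{b_0})^{1/\gamma}\big)^\gamma.$$

(iii) Induct on $n$, using (ii). ∎

For an ordered system, define its $i$th *cell* $A_i$ to be the set of points at which the $i$th condition is the first to fail. For equations of degree at most $D$, repeated use of (i), followed by (iii), gives the **Kraft inequality**
$$\sum_i\mu(A_i)^\gamma\le(\kappa/\gamma)^D\qquad(0<\gamma\le1).\tag{2}$$

*Proof of Theorem 3.* If we delete some conditions, every new solution lies in the cell of a deleted condition. In (a) and (c) we keep the conditions whose cells have measure at least a threshold $\theta$.

(a) Put $v=\ln(1/\varepsilon)/D$, $\gamma=1/(2+v)$, $Q=(\kappa/\gamma)^D$ and $\theta=(\varepsilon/Q)^{1/(1-\gamma)}$. By (2), the deleted cells have total measure at most $Q\theta^{1-\gamma}=\varepsilon$. The number kept is at most
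$$Q\theta^{-\gamma}=Q\,(Q/\varepsilon)^{1/(1+v)}\le Q\,(2\kappa)^D3^D,$$
since $(2+v)^{1/(1+v)}\le2$.

(b) The indicator of $\phi(x)\notin E$ has degree at most $p-1$ over $\mathbb F_p$. So (a) gives the upper bound, the case $|S|=1$ being trivial.

For optimality take $\varepsilon=p^{-n}/2$, so that any approximation must be exact. For $p=2$, a single point needs $n$ conditions. For odd $p$, split $[n]$ into $p-1$ equal parts. Let $V$ consist of the $0/1$ vectors whose support misses some part. It is defined by the conditions $x_j\in\{0,1\}$ and $\sum_{j\in\tau}x_j\ne p-1$, where $\tau$ ranges over transversals of the parts.

Suppose a linear condition $\phi(x)\in E$ holds on $V$ and fails at $1_\tau$. Then $\tau\subseteq\operatorname{supp}\phi$, since every proper subset of $\tau$ gives a point of $V$. If the inclusion were strict, $\operatorname{supp}\phi$ would contain $p-1$ elements that miss some part. The Cauchy–Davenport theorem would then give $\phi(V)=\mathbb F_p$, which is impossible. So each of the $(n/(p-1))^{p-1}$ transversals needs its own condition. This holds for every $S\supseteq\{0,1\}$.

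(c) Replace the conditions by inequations. Let $B$ be the union of the cells of measure less than $\theta$. Suppose all vertices of a box lie in $B$, and take a vertex whose cell has the least index $i$. By Lemmas 4 and 5, another vertex also violates inequation $i$. By minimality it lies in $A_i$ too.

By (HC) with $t$ close to 2, there is $c>0$ such that two given vertices of a random box both lie in $A_i$ with probability $\|T_{\sqrt\rho}1_{A_i}\|_2^2\le\mu(A_i)^{1+c}$. Hence (1) gives $\mu(B)^{2^r}\le4^r\theta^c$. We may therefore take $\theta=\varepsilon^{O(1)}$, and we keep at most $1/\theta$ conditions.

(d) By [BBR], there is a polynomial over $\mathbb Z_6$ of degree $w=O(\sqrt t)$ that vanishes on $\{0,1\}^t$ exactly at $0$. Take a Boolean variable $y_T$ for each nonempty $T\subseteq[t]$ with $|T|\le w$, so that $n=2^{O(\sqrt t\log t)}$. For $|T|\ge2$ and $j\in T$, impose
$$y_{T\setminus\{j\}}+y_{\{j\}}-2y_T\in\{0,1\}\pmod 6.$$
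These conditions force $y_T=\prod_{j\in T}y_{\{j\}}$ and leave $2^t$ points.

For each of these points, a reflection of the polynomial gives a linear condition excluding that point and none of the others. With $\varepsilon=2^{-n-1}$, a sparsifier must keep all $2^t$ of these conditions, and $2^t$ is superpolynomial in $L$. ∎

## 4. Regularization by coordinate queries

A *$p$-tuple* is a tuple of functions $\Omega^n\to\mathbb F_p$ of degree at most $D$. A *level set* of a tuple is obtained by prescribing the values of some of its members. In this section $K\ge\max(2,\log n)$, and $\Omega$ may be any fixed alphabet.

**Proposition 7.** For each $p\in\Pi$, let $Z_p$ be a $p$-tuple of length at most $K$. There is a coordinate tree of depth $\operatorname{poly}(K)$ such that, apart from leaves of total measure at most $2^{-K}$, every leaf $C$ satisfies
$$\Big|\mu_C\Big(\bigcap_pX_p\Big)-\prod_p\mu_C(X_p)\Big|\le2^{-K}\tag{3}$$
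for all level sets $X_p$ of $Z_p$.

A set $S$ of at most $K$ free coordinates of $C$ is *$K$-influential for $Z$ on $C$* if
$$|\mu_C(X\mid x_S=a)-\mu_C(X)|>2^{-K}$$
for some $a\in\Omega^S$ and some level set $X$ of $Z$.

**Proposition 8.** Let $Z$ be a $p$-tuple of length at most $K$, and let $C_1\supseteq\dots\supseteq C_{M+1}$ be subcubes. Suppose that for each $i\le M$ some set $S_i$ is $K$-influential for $Z$ on $C_i$ and is fixed in $C_{i+1}$. Then $M\le\operatorname{poly}(K)$.

### 4.1 Lifting to vector spaces

For each $p$, fix a surjection from $G_p=\mathbb F_p^\kappa$ to $\Omega$. Define a distribution $\sigma$ on $\Sigma=\prod_pG_p$ by choosing a uniform letter and then a uniform preimage of it in each $G_p$.

A *$p$-polynomial* on $\Sigma^n$ is an ordinary polynomial over $\mathbb F_p$ in the $G_p$-components, and its degree is its ordinary degree. Members of a $p$-tuple lift to $p$-polynomials of degree at most $e_0=D\kappa|H|$. We call the $n$ coordinates *sites*.

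For the induction, we allow any fixed finite $\mathbb F_p$-spaces $G_p$, possibly zero. We also allow any fixed $\sigma$ whose marginal on each $G_p$ has full support. Expectations are with respect to $\sigma^n$.

Put $\psi_p(t)=\exp(2\pi it/p)$ and $m_p=\prod_{p'\in\Pi\setminus\{p\}}p'$. A *$p$-foreign phase* is a function $\exp(2\pi iQ/m_p)$, where $Q:\Sigma^n\to\mathbb Z_{m_p}$ is a sum of functions of at most $e_0$ sites each.

Given $e\le e_0$, call $P$ *$(M,\delta)$-reducible* if there is a random function $\Phi$ such that:

- $\Phi$ is always a function of at most $M$ $p$-polynomials of degree less than $e$;
- $\Pr[\Phi(y)\ne P(y)]\le\delta$ for **every** $y$.

Because the error bound is pointwise, reducibility passes to subcubes.

We prove the following two statements together. Both can be applied within any subcube.

**I($e$).** For each $p$, let $W_p$ be a space of dimension at most $K$ of $p$-polynomials of degree at most $e$. There is a coordinate tree of depth $\operatorname{poly}(K)$ such that, apart from leaves of total measure at most $2^{-K}$, every leaf $C$ satisfies
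$$\big|\mathbb E_C\big[(\psi_p(P)-\mathbb E_C\psi_p(P))\,b\big]\big|\le2^{-K}\tag{4}$$
for all $p$, all $P\in W_p$ and all $p$-foreign $b$.

**R($e$)**, for $e\ge2$. Let $P$ be a $p$-polynomial of degree at most $e$. If $|\mathbb E\,\psi_p(P)b|\ge2^{-K}$ for some $p$-foreign $b$, then $P$ is $(\operatorname{poly}(K),2^{-K})$-reducible.

### 4.2 Proof of I(1)

Suppose an affine $p$-polynomial $P$ depends on $s$ sites. At each of these sites, choose two points of $\operatorname{supp}\sigma$ at which the contribution of that site to $P$ is $0$ and $1$. Write $\sigma$ as a mixture that gives constant weight to the uniform distribution on this pair.

Except with probability $2^{-\Omega(s)}$, the pair is selected at $\Omega(s)$ sites. Fixing all other sites and applying (ES), we get $|\mathbb E\,\psi_p(P)b|\le2^{-\Omega(s)}$ for large $s$. This holds for every foreign $b$, including $b=1$.

Now let $s$ be a large constant multiple of $K$. While some member of some $W_p$ depends on between $1$ and $s$ free sites, query those sites. Each step lowers the total dimension of the restricted spaces modulo constants, so there are at most $kK$ steps. At the end, each member is constant or depends on more than $s$ sites. In both cases (4) holds.

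### 4.3 I($e-1$) implies R($e$)

Write $\delta=2^{-K}$ and $\varphi=\psi_p(P)$. In Steps 1 and 2 we assume that $\Sigma=G_p$ and that $\sigma$ is uniform.

*Step 1: a large Fourier coefficient.* Write $g_h(y)=g(y+h)\overline{g(y)}$. Since $\delta^2\le\mathbb E_h|\mathbb E\,\varphi_hb_h|$, at least a $\delta^2/2$ fraction of the $h$ satisfy $|\mathbb E\,\varphi_hb_h|\ge\delta^2/2$. Here $b_h$ is foreign, and $\varphi_h$ is the phase of a polynomial of degree less than $e$.

For each such $h$, statement I($e-1$) with parameter $2K+5$ gives a subcube $C$, fixing at most $s=\operatorname{poly}(K)$ sites, with $|\mathbb E_C\varphi_h|\ge\delta^2/4$. Therefore
$$|\widehat{\varphi_h}(\xi)|\ge\delta^2|G_p|^{-s}/4$$
for some linear form $\xi$ supported on at most $s$ sites. There are only $2^{\operatorname{poly}(K)}$ such forms, because $K\ge\log n$. So one of them satisfies
$$2^{-\operatorname{poly}(K)}\le\mathbb E_h|\widehat{\varphi_h}(\xi)|^2=\sum_\zeta|\hat\varphi(\zeta)|^2|\hat\varphi(\zeta-\xi)|^2\le\max_\zeta|\hat\varphi(\zeta)|^2.$$
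Thus, for some linear $\zeta$, the polynomial $Q=P-\zeta$ has bias $\beta=\mathbb E\,\psi_p(Q)$ with $|\beta|\ge2^{-\operatorname{poly}(K)}$.

*Step 2: decoding from derivatives.* This step follows [BV, KLP]. Choose $h_1,\dots,h_t$ uniformly and independently, and put $h_w=\sum_iw_ih_i$ for nonzero $w\in\{0,1\}^t$. For every $y$, the points $y+h_w$ are uniform and pairwise independent. So the average over $w$ of $\psi_p(Q(y+h_w)-Q(y))$ has mean $\beta\psi_p(-Q(y))$ and variance at most $1/(2^t-1)$.

The $p$ possible means are at least $4|\beta|/p$ apart. By Chebyshev's inequality, the average determines $Q(y)$ with error probability at most $\delta'$ for some $t=\operatorname{poly}(K)+O(\log(1/\delta'))$.

Expanding in $w$ shows that the differences $Q(y+h_w)-Q(y)$ lie in the span of at most $(t+1)^e$ polynomials in $y$ of degree less than $e$. Adding $\zeta$ to these, we conclude that $P$ is $(\operatorname{poly}(K+\log(1/\delta')),\delta')$-reducible for every $0<\delta'<1$.

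*Step 3: general $\sigma$.* Choose a section $\iota:G_p\to\operatorname{supp}\sigma$. Write $\sigma=\alpha\sigma'+(1-\alpha)\sigma''$, where $\alpha>0$ is constant and $\sigma'$ is the image of the uniform measure under $\iota$.

For a set $T$ of sites, let $P_T$ be $P$ with all variables outside $T$ set to zero. Any other fixing of those variables gives a polynomial that differs from $P_T$ by one of degree less than $e$.

Let $v$ be an integer equal to a large constant multiple of $K^2$, up to rounding, and put $\delta'=\delta/(v+1)^e$. Call $T$ *good* if $P_T$ is $(M,\delta')$-reducible, where $M=\operatorname{poly}(K)$ is sufficiently large. Subsets of good sets are good.

Let $T$ be the random set of sites at which $\sigma'$ is selected. With probability at least $\delta/2$, some fixing outside $T$ leaves correlation at least $\delta/2$ under $\sigma'$ on $T$. By Steps 1 and 2, such a $T$ is good.

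A union of $K+1$ independent sets of density $\alpha/(K+1)$ has density at most $\alpha$, and it is good only if all of them are good. Hence a set of density $\alpha/(K+1)$ is good with probability at least $1/2$. By (PP), there is a family $\mathcal U$ such that every set that is not good contains a member of $\mathcal U$, and
$$\sum_{U\in\mathcal U}q_0^{|U|}\le1/2,\qquad q_0=\Omega(K^{-2}).$$

We take $v\ge2e/q_0$. Assign the sites independently and uniformly to $v$ parts. For $I\subseteq[v]$ with $|I|\le e$, let $T_I$ be the union of the parts indexed by $I$. Let $J_I$ be the union of a maximal disjoint family of members of $\mathcal U$ inside $T_I$. Summing over disjoint families,
$$\Pr[|J_I|\ge s]\le2^{-s}\prod_{U\in\mathcal U}\big(1+q_0^{|U|}\big)\le2^{1-s}.$$
So for some assignment, $J=\bigcup_IJ_I$ has size $\operatorname{poly}(K)$. Every $T_I\setminus J$ is good, since it contains no member of $\mathcal U$.

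Each monomial meets at most $e$ parts. By inclusion–exclusion, $P_{[n]\setminus J}$ is therefore a linear combination of the at most $(v+1)^e$ polynomials $P_{T_I\setminus J}$. Finally, $P-P_{[n]\setminus J}$ is a sum of $O(|J|)$ products, each of a variable and a polynomial of degree less than $e$. This proves R($e$).

### 4.4 I($e-1$) and R($e$) imply I($e$)

We build the tree in stages. Put $\delta=2^{-K}/(8(kK+1))$.

Suppose a stage begins at $C$. Let $W'_p$ be the span of those $P\in W_p$ with $|\mathbb E_{C'}\psi_p(P)b|\ge2^{-K-1}$ for some foreign $b$ and some subcube $C'$ at which this stage or an earlier stage began.

Choose a basis of each $W'_p$ from these polynomials. Apply R($e$) with a larger parameter, restrict to $C$, and fix the randomness by averaging. For each $p$ we obtain $M=\operatorname{poly}(K)$ polynomials of degree less than $e$ that determine all members of $W'_p$ outside a common exceptional set. This set has relative measure at most $\delta^2$ in $C$.

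Apply I($e-1$) on $C$ to the spans of these new polynomials, with accuracy $\delta|H|^{-M}$. Apart from leaves of relative measure $2\delta$, its conclusion holds and the exceptional set has relative measure at most $\delta$.

A function on $\mathbb F_p^M$ bounded by 1 has Fourier $\ell_1$-norm at most $p^M$. So on these leaves the left side of (4) is at most $5\delta\le2^{-K}$ for every $P\in W'_p$.

At each leaf, recompute the spaces $W'_p$. If one of them has grown, begin a new stage. Otherwise stop. In that case (4) holds for every $P\notin W'_p$, by the definition of $W'_p$.

There are at most $kK+1$ stages on any path, and each has the same polynomial depth bound. The exceptional leaves have total measure at most $2\delta(kK+1)\le2^{-K}$. This completes the induction.

### 4.5 Proofs of the propositions

*Proof of Proposition 7.* Apply I($e_0$), with accuracy $2^{-K}/k$, to the spans of the lifted tuples. The indicator of a level set of $Z_p$ is an average of unimodular multiples of phases $\psi_p(P)$ from the corresponding span. A product of such phases for the other primes is $p$-foreign. So (4), applied one prime at a time, gives (3).

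To obtain a tree on $\Omega^n$, choose independently a random lift of each letter at each site, and run the lifted tree on the lifted input. For some choice of lifts, the exceptional leaves have measure at most $2^{-K}$. ∎

*Proof of Proposition 8.* For a suitable $a_i$, the function $\chi_i=1[x_{S_i}=a_i]-\kappa^{-|S_i|}$ satisfies $|\mathbb E_{C_i}\psi_p(P_i)\chi_i|\ge(2\kappa)^{-K}$ for some $P_i$ in the span of $Z$.

Lift the subcubes consistently and increase $K$. It suffices to prove $M\le\operatorname{poly}(K)$ under the following assumptions, by induction on $e$:

- the $P_i$ lie in a space of dimension at most $K$ of $p$-polynomials of degree at most $e$;
- $\chi_i$ is a function of the $G_p$-components on $S_i$, with mean zero and $|\chi_i|\le1$;
- $|\mathbb E_{C_i}\psi_p(P_i)\chi_i|\ge2^{-K}$.

The $S_i$ are nonempty and disjoint, so $M\le n$. The span of $P_1,\dots,P_i$ is constant on an interval $I$ of at least $M/(K+1)$ indices. Choose a basis of this span from the $P_j$ with $j\le\min I$.

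Suppose $e=1$. Each free site outside $S_j$ on which $P_j$ depends contributes a factor of modulus $1-\Omega(1)$ to its correlation with $\chi_j$. So the basis depends on only $O(K^2)$ free sites of $C_{\min I}$. Every $S_i$ with $i\in I$ must meet these sites, since $\chi_i$ has mean zero. Hence $|I|=O(K^2)$.

Suppose $e\ge2$. Expanding $\chi_j$ in linear phases shows that $P_j$ plus some linear form has bias at least $2^{-O(K)}$ on $C_j$. By R($e$), each basis element is $(\operatorname{poly}(K),2^{-K-2}/(Kn))$-reducible on $C_{\min I}$.

Fix the randomness by averaging. We get $\operatorname{poly}(K)$ polynomials of degree less than $e$ that, simultaneously for all $i\in I$, determine $P_i$ outside a subset of $C_i$ of relative measure at most $2^{-K-2}$. By Fourier expansion, each $\chi_i$ has correlation at least $2^{-\operatorname{poly}(K)}$ on $C_i$ with the phase of a polynomial in their span. The induction hypothesis gives $|I|\le\operatorname{poly}(K)$. ∎

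## 5. Violations survive coordinate queries

The queries in Proposition 7 might destroy the violation we want to examine. We show that, after suitable preparation, it survives with inverse polynomial probability.

Given a $p$-tuple $Z_p$, define the *doubled tuple* $\widetilde Z_p$ over the alphabet $\Omega\times(\Omega\times[r])^2$. At $(x,u,u')$, it lists the values of $Z_p$ at all vertices of the boxes $(x,u)$ and $(x,u')$. Its members have degree at most $D$.

Call $(Z_p)_{p\in\Pi}$ *$s$-stable* if no set is $s$-influential for any $\widetilde Z_p$. In that case every level set $A_p$ of $Z_p$ satisfies
$$|\mu(A_p\mid x_S=a)-\mu(A_p)|\le2^{-s}\qquad(|S|\le s).\tag{5}$$

**Lemma 9.** For $K\ge2$ there are $K^*=\operatorname{poly}(K)$ and $\theta=1/\operatorname{poly}(K)$ with the following property. Let $A_p$ be a level set of $Z_p$, let $f_p:\Omega^n\to\mathbb F_p$ have degree at most $D$, and put $F_p=A_p\cap\{f_p=1\}$. Suppose $\mu(\bigcap_pF_p)\ge2^{-K}$. Let $\mathcal T$ be a coordinate tree of depth at most $h$, where $h\ge1$, and suppose $(Z_p)$ is $s$-stable for some $s\ge K^*h$. Then the leaves $C$ with $\mu_C(F_p)\ge2^{-K^*}$ for all $p$ have total measure at least $\theta$.

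It matters later that $K^*$ and $\theta$ do not depend on $h$ or on the lengths of the tuples.

*Proof.* Put
$$t=\lceil r\ln(\kappa(K+1))\rceil,\qquad B=2^{rt},\qquad\tau_0=\frac{2^{-K}}{4k},\qquad\tau_{i+1}=\frac{\tau_i^{2^r}}{2^{r+1}}.$$
Both $B$ and $\log(1/\tau_t)$ are $\operatorname{poly}(K)$. Choose $K^*=\operatorname{poly}(K)$ with $K^*\ge B$ and $2^{-K^*}\le\tau_t^2/B$.

For $|S|\le s$, call $a\in\Omega^S$ *$i$-heavy* if $\mu(F_p\mid x_S=a)\ge\tau_i$ for all $p$.

**Claim.** If $i<t$ and $a$ is $i$-heavy, then for every direction $w$ on $S$, the box $(a,w)$ has an $(i+1)$-heavy vertex $a^\omega$ with $\omega\ne0$.

Fix $p$. Let $b_w(y)$ be the probability that the box $(y,u)$ lies in $A_p$, given $u_S=w$. For any $w,w'$, the quantity $\mathbb E[b_wb_{w'}\mid y_S=a]$ is the probability of one fixed level set of $\widetilde Z_p$, given the data $(a,w,w')$ on $S$. Stability therefore gives
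$$\mathbb E[(b_w-b_{w'})^2\mid y_S=a]\le4\cdot2^{-s}.$$

Choose $w'$ with replacement vector $a$, so that the whole box stays in the subcube $y_S=a$. Applying (1) to $F_p$ in this subcube gives $\mathbb E[1_{F_p}b_{w'}\mid y_S=a]\ge\tau_i^{2^r}$. Hence
$$\mathbb E[1_{F_p}b_w\mid y_S=a]\ge\tau_i^{2^r}-2^{1-s/2}\ge2^r\tau_{i+1}.$$

Call $\omega\ne0$ *$p$-light* if $\mu(F_p\mid x_S=a^\omega)<\tau_{i+1}$. By a union bound, some box $(y,u)$ extending $(a,w)$ lies in $A_p$, has $y\in F_p$, and has $y^\omega\notin F_p$ for every $p$-light $\omega$.

Put $g_p(\omega)=f_p(y^\omega)$. Then $g_p$ has degree at most $D$, $g_p(0)=1$, and $g_p(\omega)\ne1$ for every $p$-light $\omega$. Do this for each $p$ separately. Lemma 5 gives a nonzero $\omega$ that is not $p$-light for any $p$. This proves the claim.

Now choose $x$ and directions $u_1,\dots,u_t$ uniformly and independently. For a word $\nu=(\omega_1,\dots,\omega_t)$ of nonzero vectors, define $x_\nu$ as follows. Start at $x$, and at step $i$ move to vertex $\omega_i$ of the box with direction $u_i$ at the current point. There are at most $B$ words. Each $x_\nu$ is uniform and is $\rho$-correlated with $x$, where $\rho\le(1-1/r)^t\le1/(\kappa(K+1))$.

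Run $\mathcal T$ on all the $x_\nu$. Whenever a coordinate is queried, reveal that coordinate of $x,u_1,\dots,u_t$. Let $S$ be the set of revealed coordinates, so that $|S|\le Bh\le s$. Given the revealed data, the other coordinates remain independent and uniform. So the conditional probability that $x_\nu\in F_p$ is the density of $F_p$ in the subcube given by $(x_\nu)_S$, and likewise for $x$.

Let $E=\bigcap_pF_p$, and let $R$ be the union of the leaves in the conclusion. We discard two events.

- The probability that $x\in E$ and $x_S$ is not $0$-heavy is at most $k\tau_0\le\mu(E)/4$.
- The probability that some $(x_\nu)_S$ is $t$-heavy while $x_\nu\notin R$ is at most $kB2^{-K^*}/\tau_t\le\mu(E)/4$. This is Markov's inequality, applied conditionally on the leaf of $x_\nu$.

If $x_S$ is $0$-heavy, then $t$ applications of the claim show that some $(x_\nu)_S$ is $t$-heavy. So for some fixed $\nu$,
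$$\frac{\mu(E)}{2B}\le\Pr[x\in E,\ x_\nu\in R]\le\|T_\rho1_E\|_2\,\mu(R)^{1/2}\le2\mu(E)\mu(R)^{1/2}.$$
The last inequality uses (HC) with exponent $K+1$, together with $\mu(E)\ge2^{-K}$. Take $\theta=1/(16B^2)$. ∎

## 6. The decision tree

By Theorem 3(c), at the cost of error $\varepsilon$ we may assume that the system consists of $2^{O(L)}$ inequations. Represent each by functions $(f_p)$ as in Lemma 4. We build a tree with one-sided error $O(\varepsilon)$ that queries coordinates and these functions. This suffices, because each $f_p$ is determined by one $P_i$, and $\varepsilon$ can be rescaled.

At a node of the tree, use the following notation.

- $C$ is the subcube given by the coordinate queries so far.
- $Z_p$ is the tuple of $\mathbb F_p$-valued functions queried so far.
- $A_p\subseteq C$ is the level set of $Z_p$ given by the answers.
- $Y=\bigcap_pA_p$ is the set of inputs reaching the node.

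Put $\eta=(4k\kappa)^{-2D}/16$, and let $0<\tau<1$. Besides coordinate queries, we allow two kinds of *move*.

- A **rare query** asks for one $f_p$ with $\Pr[f_p=1\mid Y]\le\eta$ and $\mu_C(A_p\cap\{f_p=1\})\ge\tau$.
- A **test** asks for all the $f_p$ of an inequation that is violated with probability at least $\eta^k/2$ given $Y$. If it is violated, the tree rejects.

**Lemma 10.** There are $K_0=O(L)$, independent of $\tau$, and $N=\operatorname{poly}(L+\log(1/\tau))$ with the following property. In any finite tree built from coordinate queries and moves, with probability at least $1-3\varepsilon$ the path contains fewer than $N$ moves and has $\mu_C(Y)\ge2^{-K_0}$ throughout.

*Proof.* Each test ends the path with constant probability. So, except with probability $\varepsilon$, there are at most $t_0=O(L)$ tests.

Take $0<\gamma\le1/(4k)$ and $z=\gamma/\kappa$. Let $\operatorname{cap}_p$ be the capacity over $\mathbb F_p$, computed within the current subcube. Define
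$$W=\mu_C(Y)^{-1/2}\prod_p\operatorname{cap}_p(A_p).$$
Initially $W=1$. Since $Y\subseteq A_p$, Lemma 6(iii) gives
$$W\ge\mu_C(Y)^{k\gamma-1/2}\ge\mu_C(Y)^{-1/4}\ge1.\tag{6}$$
Let $W'$ be the value after the next step. Expectations below are conditional on the current node.

*Coordinate query.* Let $C_b$ be the resulting subcubes. The answer $b$ has probability $\mu_{C_b}(Y)/(\kappa\mu_C(Y))$. Apply Hölder's inequality with exponents $2,2k,\dots,2k$, and then Lemma 6(ii), noting that $2k\le1/\gamma$. This gives
$$\mathbb EW'=\mu_C(Y)^{-1}\,\mathbb E_b\Big[\mu_{C_b}(Y)^{1/2}\prod_p\operatorname{cap}_p(A_p\cap C_b)\Big]\le W,$$
where $b$ is uniform and the capacities are computed in $C_b$.

*Test.* There are at most $2^k$ outcomes, and capacities cannot increase. An outcome of probability $\pi$ contributes at most $\sqrt\pi\,W$ to $\mathbb EW'$. Hence $\mathbb EW'\le2^kW$.

*Rare query.* Let $c,c_0,c_1$ be the capacities of $A_p$, $A_p\cap\{f_p=0\}$ and $A_p\cap\{f_p=1\}$. Lemma 6 gives $c_0+z^Dc_1\le c\le1$ and $c_1\ge\tau^\gamma$. If $\lambda>0$ satisfies $\lambda\sqrt\eta\le z^D/2$, then
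$$\frac{\mathbb E[\lambda^{f_p}W']}W\le\frac{c_0+\lambda\sqrt\eta\,c_1}c\le1-\frac{z^Dc_1}{2c}\le\exp(-z^D\tau^\gamma/2).$$

Let $t$ count the tests so far, $Q$ the rare queries, and $U$ the rare queries answered 1. The three estimates show that
$$W\,\lambda^U\exp(z^D\tau^\gamma Q/2)\,2^{-kt}$$
is a nonnegative supermartingale starting at 1. Except with probability $\varepsilon$, it never exceeds $2^L$. We use this twice.

First take $\gamma=1/(4k)$ and $\lambda=2$, which the choice of $\eta$ permits. By (6),
$$\mu_C(Y)^{-1/4}\,2^U\le2^{L+kt_0}.$$
Thus $U=O(L)$, and we may take $K_0=4(L+kt_0)$.

Next take $\gamma=1/(4k+\log(1/\tau))$ and $\lambda=z^D/2$. Then $\tau^\gamma\ge1/2$, so
$$Q\le4z^{-D}\big(L+kt_0+U\ln(1/\lambda)\big)=\operatorname{poly}(L+\log(1/\tau)).\qquad∎$$

### Proof of Theorem 1

Choose parameters in the following order.

1. Take $K_0$ from Lemma 10. Take $K_1=O(L)$ such that $2^{-K_1}$ is at most $\varepsilon2^{-K_0}$ divided by the number of inequations.
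2. Take $K^*$ and $\theta$ from Lemma 9 with $K=K_1$. Put $\tau=2^{-K^*}$, and take $N$ from Lemma 10.
3. Take $K_2\ge N+1+\log n$ such that $\delta=2^{-K_2}$ is at most a sufficiently small constant times $\min(\theta,2^{-K_0},\tau^k)$.
4. Let $h$ be the depth bound in Proposition 7 with $K=K_2$. Put $s=\max(K^*h,2^{r+1}K_2)$.

We can arrange that $N$, $1/\theta$, $h$ and $s$ are all $\operatorname{poly}(L+\log n)$.

The tree runs in rounds. To *give up* means to stop and accept. Each round has four steps.

**Step 1.** Query $s$-influential sets for the doubled tuples until $(Z_p)$, restricted to the current subcube, is $s$-stable.

In the doubled space, fixing $x_j$ corresponds to fixing the letter $(x_j,(x_j,1),(x_j,1))$. The doubled tuples have length at most $s$. So Proposition 8, applied to each prime, bounds this step by $\operatorname{poly}(s)$ queries.

**Step 2.** Give up if $\mu_C(Y)<2^{-K_0}$ or if $N$ moves have been made. Accept if $\mu_C(Y\setminus V)\le\varepsilon\mu_C(Y)$. Otherwise, by the choice of $K_1$, some inequation $(f_p)$ satisfies
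$$\mu_C\Big(\bigcap_pF_p\Big)\ge2^{-K_1},\qquad F_p=A_p\cap\{f_p=1\}.$$
Choose one.

**Step 3.** Run, within $C$, the coordinate tree of Proposition 7 for the tuples $(Z_p,f_p)$. Call a leaf $C'$ *productive* if it satisfies (3) with error $\delta$ and has $\mu_{C'}(F_p)\ge\tau$ for all $p$.

**Step 4.** At a productive leaf, make a rare query to one of the $f_p$ if possible, and otherwise test the inequation. At any other leaf, proceed to the next round.

*The move in Step 4 is legal.* At a productive leaf, let each $X_p$ be $A_p$ or $F_p$. By (3), $\mu_{C'}(\bigcap_pX_p)$ equals $\prod_p\mu_{C'}(X_p)$ up to a factor $1\pm\delta\tau^{-k}$. By the choice of $\delta$,
$$\Pr[\text{all }f_p=1\mid Y\cap C']\ge\tfrac12\prod_p\Pr[f_p=1\mid Y\cap C'].$$
If no rare query is available, each factor on the right exceeds $\eta$. The test is then legal.

*Step 3 is productive with probability at least $\theta/4$.* By Lemma 9, the productive leaves have $\mu_C$-measure at least $\theta-\delta$. It remains to account for conditioning on $Y$.

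By (3) and (5), every leaf satisfying (3) has
$$\Big|\mu_{C'}(Y)-\prod_p\mu_C(A_p)\Big|\le(k+1)\delta.$$
Averaging over all leaves shows that $\mu_C(Y)$ is within $(k+2)\delta$ of the same product. Since $\mu_C(Y)\ge2^{-K_0}$, every productive leaf has $\mu_{C'}(Y)\ge\mu_C(Y)/2$. So, given $Y$, a productive leaf is reached with probability at least $(\theta-\delta)/2\ge\theta/4$.

*Depth and error.* Give up after $O((N+L)/\theta)$ rounds. The depth is then $\operatorname{poly}(L+\log n)$. Each productive round makes a move, so at most $N$ rounds are productive. By the Chernoff bound, with a suitable constant the round limit is reached with probability at most $\varepsilon$.

By Lemma 10, the tree gives up in Step 2 with probability at most $3\varepsilon$. The remaining accepting leaves contain at most $\varepsilon$ measure of points outside $V$. The tree rejects only when it has found a violated inequation. ∎

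### Proof of Corollary 2

Take $\varepsilon=2^{-n^{c'}}$, with $c'>0$ small enough that Theorem 1 gives depth $O(\sqrt n)$. The tree has $2^{O(\sqrt n)}$ leaves.

By orthogonality of characters, the indicator of a leaf is an average of functions $\exp(2\pi iQ(x)/|H|)$, with $Q$ of degree at most $d$ over $\mathbb Z_{|H|}$. By (ES), the correlation in the corollary is at most
$$\varepsilon+2^{O(\sqrt n)-\Omega(n)}.$$
This proves the first assertion.

Each $\mathrm{AND}\circ\mathrm{ANY}_t\circ\mathrm{MOD}_m\circ\mathrm{AND}_d$ subcircuit accepts the solution set $V$ of a degree-$d$ system over $\mathbb Z_m^t$. By Fourier expansion on $\mathbb Z_q$, its acceptance probability given either value of $\mathrm{MOD}_q$ is $\mu(V)+O(2^{-n^c})$.

Suppose a majority of $M$ such subcircuits computes $\mathrm{MOD}_q$. Then the expected number that accept differs by at least 1 between the two values of $\mathrm{MOD}_q$. Hence $M=\Omega(2^{n^c})$. This last step is the discriminator argument of [HMPST]. ∎

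## References

[B] J. Bourgain, *Estimation of certain exponential sums arising in complexity theory*, C. R. Math. Acad. Sci. Paris 340 (2005).

[BBR] D. A. M. Barrington, R. Beigel and S. Rudich, *Representing Boolean functions as polynomials modulo composite numbers*, Comput. Complexity 4 (1994).

[BV] A. Bogdanov and E. Viola, *Pseudorandom bits for polynomials*, SIAM J. Comput. 39 (2010).

[CHLLTV] E. Chattopadhyay, P. Hatami, C. H. Lee, S. Lovett, A. Tal and E. Viola, *Exponential correlation bounds for polynomials*, arXiv:2609.28839.

[CL] A. Chattopadhyay and S. Lovett, *Linear systems over finite Abelian groups*, CCC 2011; ECCC TR11-048.

[CW] A. Chattopadhyay and A. Wigderson, *Linear systems over composite moduli*, FOCS 2009; ECCC TR09-084.

[GK] W. T. Gowers and T. Karam, *Low-complexity approximations for sets defined by generalizations of affine conditions*, arXiv:2306.00747.

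[GMR] P. Gopalan, R. Meka and O. Reingold, *DNF sparsification and a faster deterministic counting algorithm*, Comput. Complexity 22 (2013).

[GRS] F. Green, A. Roy and H. Straubing, *Bounds on an exponential sum arising in Boolean circuit complexity*, C. R. Math. Acad. Sci. Paris 341 (2005).

[HMPST] A. Hajnal, W. Maass, P. Pudlák, M. Szegedy and G. Turán, *Threshold circuits of bounded depth*, J. Comput. System Sci. 46 (1993).

[KLP] T. Kaufman, S. Lovett and E. Porat, *Weight distribution and list-decoding size of Reed–Muller codes*, IEEE Trans. Inform. Theory 58 (2012).

[LWZ] S. Lovett, K. Wu and J. Zhang, *Decision list compression by mild random restrictions*, J. ACM 68 (2021); arXiv:1909.10658.

[O] R. O'Donnell, *Analysis of Boolean Functions*, Cambridge University Press, 2014.

[PP] J. Park and H. T. Pham, *A proof of the Kahn–Kalai conjecture*, J. Amer. Math. Soc. 37 (2024); arXiv:2203.17207.

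[S] R. Smolensky, *On representations by low-degree polynomials*, FOCS 1993.
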